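\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{lmodern,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\capa}{cap}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Dir}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\renewcommand{\emptyset}{\varnothing}

\title{A Subcubic FPRAS for the Permanent\\ via Slow Cooling and Layered Search}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The permanent of an $n\times n$ $0/1$ matrix counts the perfect matchings of a bipartite graph. The running time of the FPRAS of Jerrum, Sinclair, and Vigoda (2004) was recently reduced to $\tO(n^6\eps^{-2})$ by Chen, Vigoda, and Yang, and then to $\tO(n^3\eps^{-2})$ by Chen, Guo, Vigoda, and Yang. We give an FPRAS with running time $n^{17/7+o(1)}+\tO(n^2\eps^{-2})$, where $17/7<2.43$. It extends to nonnegative matrices. When near-perfect matchings outnumber perfect matchings by at most a polynomial factor, the running time is $\tO(n^2\eps^{-2})$, which for fixed $\eps$ is nearly linear in the size of the matrix.

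A restricted transport inequality shows that one cooling trajectory of $\tO(n^2)$ steps estimates the permanent of a suitably scaled matrix. We find the scaling by a Monte Carlo analogue of the Hopcroft--Karp and Hungarian methods, after a preconditioning phase based on mirror descent.
\end{abstract}

\section{Introduction}

For an $n\times n$ matrix $A$, the \emph{permanent} is
\[
\per(A)=\sum_{\sigma\in S_n}\prod_{i=1}^n A_{i,\sigma(i)}.
\]
If $A$ is the adjacency matrix of a bipartite graph, this is the number of perfect matchings. Computing it exactly is $\#\mathsf P$-complete~\cite{Valiant}, so one asks for a fully polynomial randomized approximation scheme (FPRAS).

Following a proposal of Broder~\cite{Broder}, Jerrum and Sinclair~\cite{JS} gave an FPRAS for graphs in which the ratio of near-perfect to perfect matchings is polynomially bounded. Jerrum, Sinclair, and Vigoda~\cite{JSV} removed this hypothesis. Their algorithm slowly lowers the activity of the nonedges and learns, at each temperature, a weight for every pair of unmatched vertices. Bez\'akov\'a, \v Stefankovi\v c, Vazirani, and Vigoda~\cite{BSVV} brought its running time to $\tO(n^7)$ for fixed accuracy. Chen, Vigoda, and Yang~\cite{CVY} obtained $\tO(n^6)$ using restricted Poincar\'e inequalities and coupled flows.

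The best previous bound known to us is $O(n^3\eps^{-2}\log^6(n/\eps))$, due to Chen, Guo, Vigoda, and Yang~\cite{CGVY}. They show that $n$ weights per temperature suffice, and that both learning these weights and drawing a sample take time $\tO(n^2)$. Their schedule has $\tO(n)$ temperatures. Hence learning costs $\tO(n^3)$, and estimating the telescoping product costs $\tO(n^3\eps^{-2})$. We reduce both terms.

\begin{theorem}\label{thm:main}
For all $0<\eps,\delta<1$, there is a randomized algorithm that, with probability at least $1-\delta$, approximates the permanent of an $n\times n$ $0/1$ matrix within a factor $1\pm\eps$ in time
\[
\bigl(n^{17/7+o(1)}+\tO(n^2\eps^{-2})\bigr)\log(2/\delta).
\]
The same holds for nonnegative matrices with nonzero entries in $[2^{-b},2^b]$, with an extra term $n^{2+o(1)}\log(b+2)$ inside the parentheses.
\end{theorem}

\begin{corollary}\label{cor:JS}
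Consider $0/1$ matrices with positive permanent whose ratio of near-perfect to perfect matchings is at most a fixed polynomial in $n$. For this class the running time is $\tO(n^2\eps^{-2})\log(2/\delta)$.
\end{corollary}

This is the class treated in~\cite{JS}. It contains all bipartite graphs of minimum degree at least $n/2$.

The improvement has three sources. The first concerns counting. Call a matrix \emph{balanced} if replacing one column by a copy of another never increases the permanent by more than a constant factor. For a balanced matrix, we lower the weight of unmatched vertices continuously along a single trajectory. We control the error by a functional inequality for one observable, the number of unmatched vertices. No mixing time is needed, and the whole estimate costs $\tO(n^2)$.

The second source is a faster way to balance a matrix by scaling its columns. We start from the empty matching and increase the matching size. As in the algorithms of Hopcroft and Karp~\cite{HK} and Gabow and Tarjan~\cite{GT}, cheap augmentations are made in batches, and only $\tO(\sqrt n)$ augmentations are expensive. For each of the latter we run a shortest-path search in which distances are logarithms of ratios of permanents. The search estimates these distances one layer at a time, in total time $\tO(n^2)$. This already gives an $\tO(n^{5/2})$ algorithm.

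The third source is preconditioning. A short run of stochastic mirror descent, with one almost-linear-time flow computation~\cite{CKL} per step, reduces the number of searches to $\tO(n^{3/7})$.

Several ingredients come from earlier work. One-sided scaling, learning only $n$ weights, and sampling in time $\tO(n^2)$ by cooling the unmatched vertices all appear in~\cite{CGVY}, with a different chain and analysis. Our flows are the coupled flows of~\cite{CVY,CFJ}. Miao and Yin~\cite{MY} used learned transition rates and a single trajectory to count all matchings at a fixed activity in time $\tO(n^2\eps^{-2})$. Our estimator is that of Jarzynski~\cite{Jarzynski} and Neal~\cite{Neal}. Its analysis is in the spirit of transport-information inequalities~\cite{GLWY} and of~\cite{GTC}. The preconditioner adapts Gurvits's capacity argument~\cite{Gurvits}; see~\cite{DJ,KLM} for recent deterministic algorithms with weaker approximation guarantees.

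The natural goal is time $\tO(n^2)$ for every matrix and fixed $\eps$. This would be optimal, since distinguishing a zero permanent from a positive one requires reading $\Omega(n^2)$ entries. We reach this bound for the class in Corollary~\ref{cor:JS}, but not in general.

\paragraph{Organization.}
Section~\ref{sec:sketch} states three subroutines and deduces Theorem~\ref{thm:main} from them. They are developed in Sections~\ref{sec:cooling}, \ref{sec:search}, and~\ref{sec:precond}. All path-switching arguments are collected in Section~\ref{sec:switch}.

\paragraph{Conventions.}
We count real arithmetic operations, including $\exp$, $\log$, and drawing a uniform real, at unit cost. We do not treat bit complexity. The notation $\tO$ hides powers of $\log n$, and $n$ is assumed large. \emph{With high probability} (w.h.p.) means with failure probability $n^{-C}$, where $C$ can be made arbitrarily large by adjusting other constants. A \emph{sample} may have total-variation error $n^{-C}$; we couple it with an exact sample and count disagreement as a failure. A subroutine \emph{runs in time $T$} if its running time, multiplied by the indicator of success, has expectation at most $T$. We apply Markov's inequality to the total time once, at the end.

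\section{Sketch of the Permanent Algorithm}\label{sec:sketch}

Let $B$ be a nonnegative $n\times n$ matrix with $\per(B)>0$, row set $U$, and column set $V$. Let $\pi_B$ be the distribution on perfect matchings proportional to their weights. We write $V-z+a$ for the list of columns obtained by deleting $z$ and adding a new copy of $a$, and similarly for other insertions and deletions. The \emph{exchange ratio} is
\begin{equation}\label{eq:g}
g(z,a):=\frac{\per(V-z+a)}{\per(V)}=\sum_{u\in U}h(u,z)B_{ua}.
\end{equation}
Here $h(u,z)$ is the permanent of $B$ with row $u$ and column $z$ deleted, divided by $\per(B)$. Thus $1/h$ is the ideal hole weight of~\cite{JSV}.

We call $B$ \emph{$K$-balanced} if $g(z,a)\le K$ for all $z,a$. Scaling rows does not change $g$. Multiplying each column $a$ by $\xi_a>0$ multiplies $g(z,a)$ by $\xi_a/\xi_z$. We call $\xi$ a \emph{$K$-balanced scaling} if the resulting matrix is $K$-balanced.

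Let $m_k$ be the total weight of the matchings with $n-k$ edges, so $m_0=\per(B)$. By the Heilmann--Lieb theorem~\cite{HL}, there are $\mu_1,\dots,\mu_n>0$ with
\begin{equation}\label{eq:HL}
\sum_{k=0}^n m_k\omega^k=m_0\prod_{j=1}^n(1+\mu_j\omega).
\end{equation}
By Newton's inequalities, the sequence $k!\,m_k$ is therefore log-concave. We say that $B$ has \emph{excess at most $\Gamma$} if its entries lie in $[0,1]$ and $m_k\le e^{\Gamma}n^k m_0$ for all $k$. A $0/1$ matrix with positive permanent has excess $O(n\log n)$.

Our three subroutines are as follows.

\begin{theorem}[Local routine]\label{thm:local}
Given $B$ and $R\ge\log n$, there is an algorithm that runs in time $n^2R^{O(1)}$ and w.h.p.\ behaves as follows. It accepts or rejects, and it accepts if $B$ is $e^R$-balanced. Whenever it accepts:
\begin{enumerate}[label=(\roman*)]
\item it returns a $32$-balanced scaling $\xi$ with $\max\xi/\min\xi\le e^Rn^{O(1)}$;
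\item it can then produce independent samples from $\pi_B$ in time $n^2R^{O(1)}$ each;
\item it can then approximate $\per(B)$ within $1\pm\eps$, with probability $9/10$, in time $n^2R^{O(1)}\eps^{-2}$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Tightening]\label{thm:tighten}
Given a $32$-balanced matrix $B$ and columns $x,y$ with $g(x,y)\ge e^{-O(n\log n)}$, one can find, w.h.p.\ and in time $\tO(n^2)$, a $32$-balanced scaling after which $g(x,y)\ge e^{-O(\log^2n)}$.
\end{theorem}

\begin{theorem}[Preconditioning]\label{thm:precond}
Let $A$ have entries in $[0,1]$ and $\per(A)\ge2^{-n}$, and let $1\le N\le n$ be an integer. In time $Nn^{2+o(1)}$ one can find, with probability at least $0.98$, a row and column scaling of $A$ with excess $O(nN^{-1/3}\log n)$.
\end{theorem}

We combine the first two subroutines along a sequence of matrices $A_n,\dots,A_0$ of order $2n+1$. Add $n+1$ dummy rows to $A$, and extend every column of $A$ by ones. Let $x$ be the column that is $1$ on the original rows and $0$ on the dummy rows, and let $y=\one-x$. The matrix $A_k$ consists of the $n$ extended columns, $k$ copies of $x$, and $n+1-k$ copies of $y$.

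A perfect matching of $A_k$ matches $k$ original rows to copies of $x$ and the others within $A$. The remaining $n+1$ columns go to the dummy rows in any order. Therefore
\[
\per(A_k)=(n+1)!\,k!\,m_k,\qquad\text{and}\qquad r_k:=\frac{\per(A_{k+1})}{\per(A_k)}\ \text{ is nonincreasing in }k.
\]
We always scale all copies of $x$ by one factor $\xi_x$ and all copies of $y$ by one factor $\xi_y$. This loses nothing: $g(z,a)$ depends only on the scales of $z$ and $a$, so we may keep the scale of one representative copy. With $\zeta:=\xi_x/\xi_y$, the scaled matrix $A_k$ has
\[
g(x,y)=\frac1{\zeta r_{k-1}}\quad(k\ge1),\qquad g(y,x)=\zeta r_k\quad(1\le k<n).
\]
The next lemma, proved in Section~\ref{sec:switch}, lets us decrease $k$ in batches.

\begin{lemma}\label{lem:batch}
Let $0\le k'<k\le n$. A $32$-balanced scaling of $A_k$ is a $(32+2^{11}n^2\zeta r_{k'})$-balanced scaling of $A_{k'}$.
\end{lemma}

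\begin{proposition}\label{prop:balance}
If $A$ has excess at most $\Gamma$, where $1\le\Gamma=O(n\log n)$, then a $32$-balanced scaling of $A$ can be found w.h.p.\ in time $\tO(n^2\sqrt\Gamma)$.
\end{proposition}

\begin{proof}
Monotonicity gives $r_{k-1}^k\le r_0\cdots r_{k-1}=k!\,m_k/m_0$. Also $r_{n-1}=n/m_{n-1}\ge1/n$. Hence
\begin{equation}\label{eq:r}
-\log n\le\log r_{k-1}\le\Gamma/k+2\log n\qquad(1\le k\le n).
\end{equation}

The matrix $A_n$ is $(n+1)$-balanced. Indeed, deleting a column other than $x$ gives an exchange ratio of $0$ or $1$. Replacing a copy of $x$ by another column forces exactly one original row onto one of at most $n+1$ extended columns, so the permanent is at most $n(n+1)\cdot(n-1)!\,(n+1)!$. Thus Theorem~\ref{thm:local} gives a $32$-balanced scaling of $A_n$ with $\zeta\le n^{O(1)}$.

Each round starts with a $32$-balanced scaling of $A_k$ for some $k\ge1$. We have $\zeta\le n^{O(1)}$; for $k<n$ this follows from $\zeta r_k\le32$. By~\eqref{eq:r}, Theorem~\ref{thm:tighten} applies, and after using it we have $\zeta r_{k-1}\le e^{O(\log^2n)}$. By Lemma~\ref{lem:batch}, there is $R=O(\log^2n)$ such that the scaling is now $e^R$-balanced for every $A_{k'}$ with $k'<k$ and $r_{k'}\le e\,r_{k-1}$.

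Use the local routine with this $R$ as a test on $k'$. It accepts $k'=k-1$. If it accepts $k'=0$, we stop. Otherwise, binary search finds an accepted $k'\ge1$ such that $k'-1$ is rejected, and so $r_{k'-1}>e\,r_{k-1}$. The next round starts from $k'$ and the scaling returned by that test.

Every round except the last decreases $k$ and increases $\log r_{k-1}$ by at least $1$. By~\eqref{eq:r}, after $\lceil3\log n+\sqrt\Gamma\rceil$ rounds we have $k\le\sqrt\Gamma$. So there are $O(\sqrt\Gamma+\log n)$ rounds, each taking time $\tO(n^2)$. Finally, the exchange ratios between the extended columns of $A_0$ are those of $A$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Give each nonzero entry the weight $\lceil\log_2A_{ua}\rceil$. Compute a maximum-weight perfect matching and optimal dual variables, using Theorem~\ref{thm:flow} below. If there is no perfect matching, output $0$. Otherwise, scaling by the dual variables makes all entries at most $1$ and the matching entries at least $1/2$. This takes time $n^{2+o(1)}\log(b+2)$.

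Apply Theorem~\ref{thm:precond} with $N=\lceil n^{3/7}\rceil$, obtaining excess $O(n^{6/7}\log n)$. Then apply Proposition~\ref{prop:balance}. These two steps take time $n^{2+3/7+o(1)}$. Estimate the permanent of the balanced matrix by Theorem~\ref{thm:local} with $R=\log n$, and divide by the scaling factors.

Abort if the time exceeds $100$ times its expected bound. The execution then succeeds with probability at least $3/4$, and we return the median of $O(\log(2/\delta))$ executions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:JS}]
By~\eqref{eq:g}, $g\le m_1/m_0\le n^{O(1)}$. Apply Theorem~\ref{thm:local} directly with $R=O(\log n)$, and amplify as above.
\end{proof}

\section{Restricted Transport Inequalities and Slow Cooling}\label{sec:cooling}

\subsection{The Assignment Chain}

Give each column $a$ and its copies a \emph{vacancy weight} $\omega_a\ge0$, and put $B_{\emptyset a}:=\omega_a$. An \emph{assignment} on a list $W$ is a map $\sigma:W\to U\cup\{\emptyset\}$ that uses no row twice. Its weight is $B(\sigma):=\prod_{a\in W}B_{\sigma(a),a}$. A column mapped to $\emptyset$ is \emph{vacant}, and $k(\sigma)$ is the number of vacant columns. An unused row is \emph{free}.

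Let $Z(W)$ be the total weight of the assignments on $W$, and let $Z=Z(V)$. Let $\pi$ and $\pi^{+b}$ be the distributions proportional to weight on assignments on $V$ and on $V+b$. Define
\[
\kappa_b:=\frac{Z(V+b)}Z,\qquad G(a,b):=\frac{Z(V-a+b)}Z .
\]
The following inequalities are variants of those in~\cite[Section~6]{BSVV}.

\begin{lemma}\label{lem:switch}
For all columns $z,a,b$,
\[
\kappa_aZ(V-a)\le Z,\qquad \kappa_aG(a,b)\le2\kappa_b,\qquad g(z,a)g(a,b)\le2g(z,b).
\]
\end{lemma}

Fix \emph{rates} $c_a>0$. The \emph{assignment chain} runs in continuous time. For every column $a$, and every $i$ that is either $\emptyset$ or a free row, it sets $\sigma(a):=i$ at rate $c_aB_{ia}$. We identify this \emph{move} with the assignment $\tau$ on $V+a'$ that extends $\sigma$ by $\tau(a')=i$, where $a'$ is a copy of $a$. The move occurs in stationarity at rate
\[
q(\tau):=c_aB(\tau)/Z .
\]
Exchanging the values at $a$ and $a'$ gives the reverse move, so the chain is reversible with respect to $\pi$. Let $\nabla_\tau f$ be the change in $f$ under the move. The Dirichlet form is
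\[
\Dir(f)=\tfrac12\sum_\tau q(\tau)(\nabla_\tau f)^2,
\]
where the sum is over all moves at all columns. Let $\lambda_b(\sigma)$ be the total rate of moves at column $b$ from $\sigma$, and let $\lambda=\sum_b\lambda_b$. Then
\begin{equation}\label{eq:sizebias}
\E_\pi[\lambda_bf]=c_b\kappa_b\,\E_{\tau\sim\pi^{+b}}[f(\tau|_V)].
\end{equation}

To simulate a move, choose $i$ with probability proportional to $\sum_ac_aB_{ia}$ from a search tree holding $\emptyset$ and the free rows. Then choose $a$ from a table for $i$. Each table takes time $O(n)$ to build, and each move takes time $O(\log n)$.

\subsection{Two Restricted Inequalities}

For $L\ge1$, call the rates \emph{$L$-admissible} if $c_b\kappa_b\le L$ and $c_bG(a,b)\le Lc_a$ for all $a,b$. Call them \emph{rough} if $c_a\kappa_a\in[1/6,2]$ for all $a$. By Lemma~\ref{lem:switch}, rough rates are $24$-admissible.

\begin{lemma}\label{lem:flow}
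\begin{enumerate}[label=(\roman*)]
\item For every $b$ with $\kappa_b>0$, there is a coupling of $\tau\sim\pi^{+b}$ and $\sigma\sim\pi$ with $k(\tau)-k(\sigma)\in\{0,1\}$. If the rates are $L$-admissible, it satisfies, for every $f$,
\[
c_b\kappa_b\,\E\bigl[(f(\tau|_V)-f(\sigma))^2\bigr]\le2Ln\,\Dir(f).
\]
\item If the rates are rough, then $|\Cov_\pi(k,f)|\le3\sum_\tau q(\tau)|\nabla_\tau f|$ for every $f$.
\end{enumerate}
\end{lemma}

Lemmas~\ref{lem:switch} and~\ref{lem:flow} are proved in Section~\ref{sec:switch}. Their first consequence is a continuous-time analogue of the restricted variance bound of~\cite{CVY}.

\begin{lemma}\label{lem:count}
Run the chain from $\pi$ with $L$-admissible rates for time $T=2^{14}L^2n$, and let $N_b$ be the number of moves at $b$. Then $\E N_b=Tc_b\kappa_b$ and $\Pr[\,|N_b/T-c_b\kappa_b|>1/16\,]\le1/4$.
\end{lemma}

\begin{proof}
By~\eqref{eq:sizebias}, Lemma~\ref{lem:flow}(i), and Jensen's inequality, $\Cov_\pi(\lambda_b,f)^2\le2L^2n\,\Dir(f)$ for every $f$. In particular, $\bar\lambda:=\lambda_b-c_b\kappa_b$ is orthogonal to the kernel of the generator $\mathcal L$. Solve $-\mathcal Lf=\bar\lambda$. Then $\Dir(f)=\Cov_\pi(\lambda_b,f)$, so this quantity is at most $2L^2n$. By the spectral decomposition,
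\[
\Var\int_0^T\lambda_b(X_t)\,dt\le2T\int_0^\infty\E_\pi[\bar\lambda\,e^{t\mathcal L}\bar\lambda]\,dt=2T\,\Dir(f)\le4L^2nT.
\]
The difference between $N_b$ and this time integral is a martingale with variance $Tc_b\kappa_b\le LT$. Hence $\Var N_b\le10L^2nT$, and Chebyshev's inequality applies.
\end{proof}

The second consequence is the transport inequality that drives the cooling. Write $\|f\|^2=\E_\pi f^2$.

\begin{lemma}\label{lem:transport}
There is an absolute constant $C_1\ge1$ such that, for rough rates and every $f$,
\begin{align}
\E_\pi[\lambda f^2]&\le C_1\bigl(n\|f\|^2+n^2\Dir(f)\bigr),\label{eq:rate}\\
|\Cov_\pi(k,f^2)|&\le C_1\bigl(\sqrt{n\,\Dir(f)}\,\|f\|+n\,\Dir(f)\bigr).\label{eq:TI}
\end{align}
\end{lemma}

\begin{proof}
By~\eqref{eq:sizebias} and Lemma~\ref{lem:flow}(i), $\E_\pi[\lambda_bf^2]\le4\|f\|^2+96n\,\Dir(f)$. Summing over $b$ gives~\eqref{eq:rate}. Next apply Lemma~\ref{lem:flow}(ii) to $f^2$ and factor each difference of squares. Cauchy--Schwarz and reversibility give
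\[
|\Cov_\pi(k,f^2)|\le3\sqrt{2\Dir(f)}\sqrt{4\,\E_\pi[\lambda f^2]}.
\]
Now use~\eqref{eq:rate} and enlarge the constant.
\end{proof}

\subsection{Sampling Consequences}

Assume now that $B$ has entries in $[0,1]$ and that all vacancy weights equal $\omega=e^{-\beta}$. We have $\omega\le\kappa_b\le\omega+n$. The coupling in Lemma~\ref{lem:flow}(i) gives
\begin{equation}\label{eq:kappa}
\frac{d}{d\beta}\log\kappa_b=\E_\pi k-\E_{\pi^{+b}}k\in[-1,0].
\end{equation}

We start at $\beta_0=-2\log n$. At this value, let each column $a$ choose $i\in U\cup\{\emptyset\}$ independently with probability proportional to $B_{ia}$, and reject if a row is repeated. This samples $\pi$ exactly. All columns are vacant with probability at least $1/e$, so a constant number of attempts suffices in expectation.

Let $\Delta:=\beta_1-\beta_0>0$. A \emph{cooling run} starts from this exact sample and runs the chain $X_t$ with $\beta=\beta_0+vt$ until time $T=\Delta/v$. It returns $X_T$ and the weight
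\[
W:=\exp\Bigl(-v\int_0^Tk(X_t)\,dt\Bigr).
\]
Write $\pi_t$ and $Z_t$ for $\pi$ and $Z$ at time $t$.

\begin{lemma}\label{lem:cool}
Suppose the rates are piecewise constant in time and rough at all times. Let $p_0\ge2$ and $v=1/(4C_1^2p_0^2n\max\{1,\Delta\})$, and put $w:=WZ_0/Z_T$. Then
\[
\E[w\,\one\{X_T=\sigma\}]=\pi_T(\sigma),\qquad \E[w^p]\le2\quad(0\le p\le p_0),
\]
and the expected number of moves is $O(nT+n^2)$.
\end{lemma}

\begin{proof}
Let $\bar k_t=\E_{\pi_t}k$. Then $\partial_t\log Z_t=-v\bar k_t$ and $\partial_t\log\pi_t=-v(k-\bar k_t)$. So $w=w_T$, where $w_t:=\exp(-v\int_0^t(k(X_s)-\bar k_s)\,ds)$. Define
\[
f_t(\sigma):=\E[w_t^p\,\one\{X_t=\sigma\}]/\pi_t(\sigma).
\]
The forward equation and reversibility give $f_0=1$ and
\[
\partial_tf_t=\mathcal L_tf_t-(p-1)v(k-\bar k_t)f_t .
\]
For $p=1$ the solution is $f_t=1$, which is the first claim.

For general $p$, take norms and Dirichlet forms with respect to $\pi_t$, and put $\gamma=2p_0vC_1$. Since $\gamma n\le1/2$, inequality~\eqref{eq:TI} gives
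\[
\frac{d}{dt}\|f_t\|^2=-2\Dir(f_t)-(2p-1)v\Cov_{\pi_t}(k,f_t^2)\le-\Dir(f_t)+\frac{\gamma^2n}{2}\|f_t\|^2 .
\]
Our choice of $v$ ensures $\gamma^2nT/2\le1/2$. Therefore $\|f_t\|^2\le2$ for all $t$, and $\int_0^T\Dir(f_t)\,dt\le2$. In particular $\E[w^p]=\E_{\pi_T}f_T\le2$.

For $p=0$, the function $f_t$ is the density of $X_t$. The expected number of moves is thus $\int_0^T\E_{\pi_t}[\lambda f_t]\,dt$. Bound $f_t$ by $(1+f_t^2)/2$ and apply~\eqref{eq:rate}.
\end{proof}

\begin{proposition}\label{prop:sampler}
Let $B$ have entries in $[0,1]$, let $R\ge\log n$, and let $0\le\beta_1=O(R)$. In time $n^2R^{O(1)}$ one can find, w.h.p., rough rates for all $\beta\in[\beta_0,\beta_1]$ and estimates within a factor $2$ of all $\kappa_b$ at $\beta_1$. Afterwards, a cooling run, or a sample from $\pi$ at $\beta_1$, takes time $n^2R^{O(1)}$.
\end{proposition}

\begin{proof}
Suppose first that we have rough rates, constant on each of $O(R)$ intervals of length at most $1$. Within an interval, the changing vacancy rate is simulated by thinning. Take $p_0$ to be a large multiple of $\log n$. By Lemma~\ref{lem:cool}, a cooling run takes time $n^2R^{O(1)}$.

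Since $\E w^2\le2$, a median of means from $O(\log n)$ runs gives, w.h.p., a number $W^*\in[3\E W,12\E W]$. Accept the endpoint of a fresh run with probability $\min\{1,W/W^*\}$, and repeat until acceptance. The truncation loses mass at most $\E[w\,\one\{w>3\}]\le2\cdot3^{1-p_0}$. Hence acceptance has constant probability, and the accepted endpoint is a sample from $\pi$.

We find the rates inductively. At $\beta_0$, the number $n^2$ is within a factor $2$ of every $\kappa_b$. Given estimates $\hat\kappa_b$ within a factor $2$ at $\beta$, the rates $c_b=1/\hat\kappa_b$ are rough on $[\beta,\beta+1]$ by~\eqref{eq:kappa}. So we can draw $O(\log n)$ samples at $\min\{\beta+1,\beta_1\}$. From each, run the chain as in Lemma~\ref{lem:count}, making $O(n^2)$ moves in expectation. W.h.p.\ the medians estimate every $c_b\kappa_b\ge1/6$ within $1/16$. This gives the next estimates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
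Scale each row to have maximum entry $1$, and apply Proposition~\ref{prop:sampler} with final vacancy weight $\omega=e^{-R}/(2n^2)$. Draw $O(\log n)$ samples, and accept if at least $3/8$ of them are perfect matchings.

If $B$ is $e^R$-balanced, then $h\le e^R$ by~\eqref{eq:g}, and so $m_1\le n^2e^Rm_0$. By~\eqref{eq:HL}, $Z/m_0\le\exp(\omega m_1/m_0)<2$. Hence we accept w.h.p. Conversely, we reject w.h.p.\ if $m_0<Z/4$. Assume from now on that $m_0\ge Z/4$.

By Lemma~\ref{lem:switch}, $g(a,b)\le4G(a,b)\le8\kappa_b/\kappa_a$. So $\xi_a=1/\hat\kappa_a$ is a $32$-balanced scaling, and its range is bounded because $\omega\le\kappa_a\le\omega+n$. This proves (i). For (ii), sample until a perfect matching appears.

For (iii), the variable $W\one\{X_T\text{ is perfect}\}$ has mean $m_0/Z_0$, and its second moment is at most $32$ times its squared mean. Also, $n^{2n}/Z_0\ge1/e$ is the probability that all columns are vacant at $\beta_0$. We estimate both quantities from $O(\eps^{-2})$ independent trials.
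\end{proof}

\section{Faster Balancing via Layered Search}\label{sec:search}

We now prove Theorem~\ref{thm:tighten}. Throughout, $K=32$ and $B$ is $K$-balanced. By Lemma~\ref{lem:switch}, $-\log g$ behaves like a directed distance up to additive constants. We build layers around $x$ that approximate this distance within a factor $O(\log n)$. We first assume that independent samples from $\pi_B$ are free, and remove this assumption in Section~\ref{sec:recycle}.

\subsection{Exploring One Layer}

For a set $S\subseteq V$ of \emph{roots}, define $F_a:=\one\{a\in S\}+\sum_{z\in S}g(z,a)$. The next lemma estimates $F$ down to a prescribed floor. Its cost depends only on the columns where $F$ is not far below that floor.

\begin{lemma}\label{lem:hop}
Let $\theta\le1$ be inverse polynomial in $n$. There is an inverse polynomial $\theta'$ with the following property. Suppose we are given $S$ and numbers $\phi_a\ge1$ with $\phi_ag(a,b)\le8K\phi_b$ for all $a,b$. Put $Y:=\{a:F_a\ge\theta'\phi_a\}$. Using $O(\log^2n)$ samples from $\pi_B$, one can w.h.p.\ find numbers $\Phi_a$ within a factor $2$ of $F_a+\theta\phi_a$, for all $a$. This takes time $\tO(n(|Y|+1))$ and reads the samples only at columns in $Y$.
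\end{lemma}

\begin{proof}
Give the roots vacancy weight $\eta$ and all other columns vacancy weight $0$. As $\eta\downarrow0$, we have $\pi\to\pi_B$, $G\to g$, and $\kappa_a/\eta\to F_a$. Hence $F_ag(a,b)\le2F_b$ by Lemma~\ref{lem:switch}.

With rates $c_a/\eta$, the assignment chain converges to the following process on perfect matchings. Each root $z$ is vacated at rate $c_z$. The free row $u$ then takes a column $a$, chosen with probability proportional to $c_aB_{ua}$, and displaces its occupant. This is repeated, with no time elapsing, until the vacant column is taken. Such an excursion ends almost surely, by finiteness and reversibility. For $\eta>0$ it lasts for time $O(\eta)$, so the sequence of moves in a fixed time interval converges in distribution. We simulate the limiting process.

Let $\psi^j:=F+2^j\theta\phi$. We approximate $\psi^j$ within a factor $2$ for $j=j_0,\dots,0$, where $j_0=O(\log n)$ satisfies $2^{j_0}\theta\ge Kn+1$. For $j=j_0$, the vector $2^{j_0}\theta\phi$ will do.

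Given an approximation $\Phi$ of $\psi^j$, put $c_a=1/\Phi_a$. Since $\psi^j_ag(a,b)\le8K\psi^j_b$, we have
\[
c_bF_b\le2,\qquad c_bg(a,b)\le32Kc_a .
\]
So the rates $c_a/\eta$ are $33K$-admissible for small $\eta$, and Lemma~\ref{lem:count} passes to the limit. Make $O(\log n)$ runs of duration $T=O(n)$, each from a new sample, and take medians. W.h.p.\ this gives estimates $\hat F_a$ with
\[
|\hat F_a-F_a|\le\Phi_a/16\le\psi^{j-1}_a/4 .
\]
Thus $\hat F+2^{j-1}\theta\phi$ approximates $\psi^{j-1}$ within a factor $2$.

In each run, the expected number of moves at $a$ is at most $Tc_aF_a\le2T\min\{1,F_a/(\theta\phi_a)\}$. If $\theta'$ is a sufficiently small inverse polynomial, then w.h.p.\ no move occurs outside $Y$. A run reads its sample only at columns where it moves. We build the table for a row only when that row first becomes free, which happens for at most $|Y|$ rows. The time bound follows.
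\end{proof}

\subsection{Building the Layers}

The edge $(u,z)$ has probability $h(u,z)B_{uz}$ under $\pi_B$. Call it \emph{heavy} if this probability is at least $\vartheta$, where $\vartheta\le n^{-4}$ is a small inverse polynomial. Draw $\sigma^*\sim\pi_B$. With probability at least $1-n^2\vartheta$, all its edges are heavy, and we assume so. Define
\[
e(z,a):=B_{\sigma^*(z),a}/B_{\sigma^*(z),z}.
\]
By~\eqref{eq:g},
\begin{equation}\label{eq:e}
\vartheta\,e(z,a)\le g(z,a)\le K .
\end{equation}
The next lemma, proved in Section~\ref{sec:switch}, splits an exchange at a cut.

\begin{lemma}\label{lem:cross}
Let $X\subseteq V$, $z\in X$, and $b\notin X$, with $g(z,b)>0$. There are a column $a\notin X$ and a row $u$ with a heavy edge into $X$ such that $g(z,b)\le2n^2\,h(u,z)B_{ua}\,g(a,b)$.
\end{lemma}

Put $\nu:=\vartheta^2/(32K)$. Call $\ell:V\to\mathbb Z$ a \emph{layering} if, whenever $\ell(b)\ge\ell(z)+2$,
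\begin{equation}\label{eq:layer}
g(z,b)\le\nu\qquad\text{and}\qquad e(z,b)\le\nu^{\ell(b)-\ell(z)-1}.
\end{equation}

\begin{lemma}\label{lem:potential}
If $\ell$ is a layering, then $g(z,b)\le8K\cdot2^{\ell(z)-\ell(b)}$ for all $z,b$.
\end{lemma}

\begin{proof}
Fix $z$ and use induction on $\ell(b)$. The claim is clear if $\ell(b)\le\ell(z)+3$ or $g(z,b)=0$. Otherwise apply Lemma~\ref{lem:cross} with $X=\{a:\ell(a)\le\ell(b)-4\}$. Let $(u,z')$ be the heavy edge with $z'\in X$, and let $z^*$ be the column with $\sigma^*(z^*)=u$.

Both $(u,z')$ and $(u,z^*)$ are heavy, so~\eqref{eq:g} gives $g(z',z^*)g(z^*,z')\ge\vartheta^2$. Hence $g(z',z^*)>\nu$, and $\ell(z^*)\le\ell(z')+1$. Thus $m:=\ell(b)-\ell(z^*)\ge3$. Since $h(u,z)B_{uz^*}\le g(z,z^*)$, we obtain
\[
g(z,b)\le2n^2\,g(z,z^*)\,e(z^*,a)\,g(a,b).
\]
The induction hypothesis applies to $g(z,z^*)$. It remains to show that $e(z^*,a)g(a,b)\le2^{-m}/(2n^2)$.

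If $\ell(a)\ge\ell(b)-1$, then~\eqref{eq:layer} bounds this product by $\nu^{m-2}K$, which suffices. Otherwise $\ell(b)-3\le\ell(a)\le\ell(b)-2$, and $g(a,b)\le\nu$. By~\eqref{eq:e} and~\eqref{eq:layer}, we always have $e(z^*,a)\le(2K/\vartheta)\,2^{\ell(z^*)-\ell(a)}$. So the product is at most $(16K\nu/\vartheta)2^{-m}=2^{-m}\vartheta/2$, which again suffices.
\end{proof}

\paragraph{The search.}
Set $\theta=\nu/7$, and \emph{settle} $x$ with $\ell(x)=0$. For $i=0,\dots,n-2$, perform the following \emph{step $i$}.
\begin{enumerate}
\item Let $\ell_i$ equal $\ell$ on settled columns and $i+1$ elsewhere. Apply Lemma~\ref{lem:hop} with $S=\{z:\ell_i(z)=i\}$ and $\phi_a=2^{i+1-\ell_i(a)}$.
\item Settle an unsettled column $b$, with $\ell(b)=i+1$, if $\Phi_b>4\theta$ or if $e(z,b)\ge\nu^{i+1-\ell(z)}$ for some previously settled $z$.
\end{enumerate}
At the end, put $\ell(b)=n$ for all unsettled $b$. Let $Y_i$ be the set $Y$ of Lemma~\ref{lem:hop} in step $i$.

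\begin{lemma}\label{lem:search}
W.h.p.\ the following hold, for some $\Lambda=O(\log n)$.
\begin{enumerate}[label=(\roman*)]
\item The function $\ell$ is a layering.
\item If $\ell(b)<n$, then $g(x,b)\ge\nu^{2\ell(b)}$.
\item Every $a\in Y_i$ satisfies $|\ell(a)-i|\le\Lambda$.
\end{enumerate}
Apart from generating samples, the search runs in time $\tO(n^2)$.
\end{lemma}

\begin{proof}
We show inductively that every $\ell_i$, including $\ell=\ell_{n-1}$, is a layering. By Lemma~\ref{lem:potential}, this also shows that $\phi$ meets the hypothesis of Lemma~\ref{lem:hop} in each step.

Suppose $\ell_i(b)\ge\ell_i(z)+2$. Then $b$ stayed unsettled in step $\ell(z)$, where $z$ was a root and $\phi_b=1$. So $g(z,b)\le F_b\le2\Phi_b-\theta\le\nu$ in that step. The column $b$ also stayed unsettled in step $\ell_i(b)-2$, which gives the second condition in~\eqref{eq:layer}. This proves (i).

Suppose $b$ is settled in step $i$. If $\Phi_b>4\theta$, then $F_b>\theta$, so some root $z$ has $g(z,b)>\theta/n$. Otherwise,~\eqref{eq:e} gives $g(z,b)\ge\vartheta\nu^{\ell(b)-\ell(z)}$ for some $z$ settled earlier. In both cases $g(z,b)\ge2\nu^{2(\ell(b)-\ell(z))}$. Now (ii) follows by induction from the last inequality of Lemma~\ref{lem:switch}.

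For (iii), consider step $i$. If $\ell(a)\le i$, then $F_a/\phi_a\le(Kn+1)2^{\ell(a)-i}$. If $\ell(a)>i$, then $F_a/\phi_a\le8Kn\,2^{i-\ell(a)}$ by Lemma~\ref{lem:potential}. Since $\theta'$ is inverse polynomial, (iii) follows.

Consequently $\sum_i|Y_i|\le(2\Lambda+1)n$ on success. Each $Y_i$ is determined before step $i$. We may therefore sum the conditional time bounds of Lemma~\ref{lem:hop} over the steps for which the partial sum obeys this bound, obtaining $\tO(n^2)$. For the second settling rule, we maintain $\max_ze(z,b)\nu^{\ell(z)}$ over settled $z$, for each $b$, in total time $O(n^2)$.
\end{proof}

\subsection{Recycling Samples}\label{sec:recycle}

The search uses $\tO(n)$ samples, and we can afford only polylogarithmically many. Reusing a sample needs justification, because the roots in later steps depend on what was read earlier. The justification is that distant steps read nearly independent parts of a matching.

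Consider an algorithm with at most $M$ \emph{sessions}. In each session it adaptively reads values $\sigma(a)$ of one perfect matching. The sessions are colored in advance. In the \emph{ideal} execution, all sessions get independent samples from $\pi_B$. In the \emph{recycled} execution, sessions of the same color share one sample. A \emph{transcript} consists of the algorithm's own randomness and all values read. For $\gamma<1$, call it \emph{$\gamma$-separated} if $g(z,a)g(a,z)\le\gamma$ whenever $z$ and $a$ are read in different sessions of the same color.

\begin{lemma}\label{lem:recycle}
The total-variation distance between the two transcripts is at most $Mn^2\gamma$ plus the probability that the ideal transcript is not $\gamma$-separated.
\end{lemma}

This lemma is also proved in Section~\ref{sec:switch}.

\begin{proof}[Proof of Theorem~\ref{thm:tighten}]
Give the $j$th run in step $i$ the color $(j,\,i\bmod\Lambda')$, where $\Lambda'=O(\log n)$ is sufficiently large. Suppose that $z$ and $a$ are read with the same color in steps $i<i'$ of a successful ideal execution. By Lemma~\ref{lem:search}, $\ell(a)-\ell(z)\ge\Lambda'-2\Lambda$. By Lemma~\ref{lem:potential},
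\[
g(z,a)g(a,z)\le8K^2\,2^{2\Lambda-\Lambda'},
\]
which is as small an inverse polynomial as we wish. By Lemma~\ref{lem:recycle}, the recycled execution can be coupled to agree with the ideal one w.h.p. It needs $O(\log^3n)$ samples, which Theorem~\ref{thm:local} supplies in time $\tO(n^2)$.

Let $D:=\max\{0,-\log g(x,y)\}$. While $D=O(n\log n)$, Lemma~\ref{lem:search}(ii) gives
\[
\ell(y)\ge\min\{n,\,D/(2\log(1/\nu))\}=\Omega(D/\log n).
\]
Multiply each column $a$ by $2^{\ell(a)}$. This multiplies $g(x,y)$ by $2^{\ell(y)}$, and the matrix is $8K$-balanced by Lemma~\ref{lem:potential}. Restore $32$-balance by Theorem~\ref{thm:local} with $R=\log n$, which changes $g(x,y)$ by a polynomial factor. The new value of $D$ is at most $(1-\Omega(1/\log n))D+O(\log n)$. After $O(\log^2n)$ repetitions, $D=O(\log^2n)$.
\end{proof}

\section{Preconditioning by Mirror Descent}\label{sec:precond}

In this section we prove Theorem~\ref{thm:precond}. We use the following results as black boxes.

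\begin{theorem}[\cite{CKL,BNW}]\label{thm:flow}
On a directed graph with $m$ edges, the following can be done w.h.p.
\begin{enumerate}[label=(\roman*)]
\item Solve a minimum-cost flow problem with unit capacities and integer costs of magnitude at most $b$, in time $m^{1+o(1)}\log(b+2)$.
\item Solve a feasible system of difference constraints, one per edge, with integer bounds of magnitude at most $b$, in time $\tO(m\log(b+2))$. This is the shortest-path problem with negative lengths.
\item Given polynomially bounded real costs $c_e$ and demands, find a nonnegative flow $f$ meeting the demands that minimizes $\sum_e(c_ef_e+f_e\log f_e)$ up to additive error $m^{-C}$, for any fixed $C$, in time $m^{1+o(1)}$.
\end{enumerate}
\end{theorem}

Raise every entry of $A$ that is smaller than $\eps_0:=2^{-n}/n!$ to $\eps_0$. This at most doubles $m_0$ and does not decrease any $m_k$. It therefore suffices to find a good scaling of the new matrix, which we again call $A$.

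For $\alpha\in\mathbb R^U$, define
\[
s_a(\alpha):=\sum_uA_{ua}e^{\alpha_u},\qquad P^\alpha_{ua}:=\frac{A_{ua}e^{\alpha_u}}{s_a(\alpha)} .
\]
The columns of $P^\alpha$ sum to $1$. Fix $\omega:=N^{-2/3}$. Our objective is
\begin{equation}\label{eq:f}
f(\alpha):=\log\frac{\sum_km_k(P^\alpha)\omega^k}{\per(P^\alpha)}
=\log\sum_{M}\frac{A(M)}{\per(A)}\prod_{a\text{ vacant}}\omega s_a(\alpha)\prod_{u\text{ free}}e^{-\alpha_u},
\end{equation}
where $M$ ranges over all matchings and $A(M)$ is the product of the entries in $M$. The function $f$ is convex and nonnegative. Since $\omega\ge1/n$, the matrix $P^\alpha$ has excess at most $f(\alpha)$.

\begin{lemma}\label{lem:capacity}
We have $\inf_\alpha f(\alpha)\le2n\sqrt\omega$.
\end{lemma}

\begin{proof}
We follow the induction of Gurvits~\cite{Gurvits}. A polynomial is \emph{stable} if it does not vanish when all its variables lie in the open upper half-plane. Differentiation and specialization of a variable to a real number preserve stability, unless the result is zero; see~\cite{Wagner}.

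The polynomial $p(w)=\prod_a\sum_uA_{ua}w_u$ is stable. The operator $T_u=1+\omega^{-1}w_u\partial_u$ also preserves stability. Indeed, suppose $q(t)$ has all its roots $t_i$ in the closed lower half-plane. Then
\[
q+\omega^{-1}tq'=tq\Bigl(\frac1t+\frac1\omega\sum_i\frac1{t-t_i}\Bigr),
\]
and for $\operatorname{Im}t>0$ the last factor has negative imaginary part.

Let $p_j$ be the result of applying $T_{j+1}\cdots T_n$ to the coefficient of $w_1\cdots w_j$ in $p$. Define
\[
\capa(p_j):=\inf_{w>0}\frac{p_j(w)}{w_{j+1}\cdots w_n}.
\]
Then $p_n=\per(A)$. Substituting $w_u=\omega e^{\alpha_u}$ in~\eqref{eq:f} shows that $\inf e^f=\omega^n\capa(p_0)/\per(A)$. It therefore suffices to prove $\capa(p_{j-1})\le\omega^{-1}e^{2\sqrt\omega}\capa(p_j)$.

For $j=n$ this holds because $p_{n-1}=(1+\omega^{-1})w_np_n$. For $j<n$, fix $w_{j+1},\dots,w_n>0$ and write $t=w_j$. Then $p_{j-1}=q+\omega^{-1}tq'$, where $q(t)$ is real-rooted with positive coefficients and $q'(0)=p_j$. With $\mu=q'(0)/q(0)$, we have $q(t)\le q(0)e^{\mu t}$ and $q'(t)\le\mu q(t)$ for $t\ge0$. At $t=\sqrt\omega/\mu$, this gives
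\[
p_{j-1}/t\le p_j\,e^{\sqrt\omega}\bigl(\omega^{-1/2}+\omega^{-1}\bigr)\le\omega^{-1}e^{2\sqrt\omega}p_j. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:scale}
Given $d\in\mathbb R_{>0}^U$ with $\sum_ud_u=n$, one can find $\alpha$ with $\|P^\alpha\one-d\|_1\le n^{-5}$ in expected time $n^{2+o(1)}$.
\end{lemma}

\begin{proof}
Among matrices with row sums $d$ and column sums $1$, the minimizer of $\sum P_{ua}\log(P_{ua}/A_{ua})$ has the form $A_{ua}e^{\alpha_u-\alpha'_a}$, because $A$ is positive. The objective is strongly convex, and $|\log A_{ua}|=O(n\log n)$. So Theorem~\ref{thm:flow}(iii) gives a matrix $\hat P$ within $n^{-8}$ of the minimizer in every entry.

The conditions $|A_{ua}e^{\alpha_u-\alpha'_a}-\hat P_{ua}|\le2n^{-8}$ are difference constraints on $(\alpha,\alpha')$. They remain feasible when their bounds are rounded inward to multiples of $n^{-9}$. Solve them by Theorem~\ref{thm:flow}(ii). Normalizing the columns then leaves an error $O(n^{-6})$ in the row sums. We check the result and repeat on failure.
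\end{proof}

\paragraph{The iteration.}
Write $P_t=P^{\alpha_t}$ and put $\eta:=\omega/4$. Obtain $\alpha_0$ from Lemma~\ref{lem:scale} with $d=\one$. For $t=0,\dots,N-1$, use Proposition~\ref{prop:sampler} to draw an assignment from $\pi$ for the matrix $P_t$ with vacancy weight $\omega$. Let $U_a$ be the set of rows not used by columns other than $a$, and define
\[
q_a:=\sum_{u\in U_a}(P_t)_{ua},\qquad Q_{ua}:=(P_t)_{ua}\,\frac{\omega+\one\{u\in U_a\}}{\omega+q_a}.
\]
The columns of $Q$ sum to $1$, and $\eta Q\le P_t/2$ entrywise. Obtain $\alpha_{t+1}$ from Lemma~\ref{lem:scale} with
\[
d=P_t\one-\eta(Q\one-\one).
\]
Every entry of $d$ is at least $\eta$. Each iteration takes time $n^{2+o(1)}$.

\begin{proof}[Proof of Theorem~\ref{thm:precond}]
We analyze the iteration with exact samples, which agrees with the actual one w.h.p. Conditioned on the other columns, column $a$ is vacant with probability $\omega/(\omega+q_a)$, and it takes $u\in U_a$ with probability $(P_t)_{ua}/(\omega+q_a)$. Differentiating~\eqref{eq:f} then shows that, given $\alpha_t$,
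\begin{equation}\label{eq:grad}
\E[Q\one-\one]=\nabla f(\alpha_t),\qquad
\E\sum_{u,a}\frac{Q_{ua}^2}{(P_t)_{ua}}\le\E\sum_a\frac2{\omega+q_a}=\frac{2\,\E k}\omega\le\frac{2f(\alpha_t)}\omega .
\end{equation}
The last inequality follows from~\eqref{eq:HL}, since $\E k=\sum_j\mu_j\omega/(1+\mu_j\omega)\le\sum_j\log(1+\mu_j\omega)$.

By Lemma~\ref{lem:capacity}, fix $\alpha^*$ with $f(\alpha^*)\le3n\sqrt\omega$. Write $\osc(\alpha)=\max\alpha-\min\alpha$. A term of~\eqref{eq:f} with one vacant column shows that $f(\alpha)\ge\osc(\alpha)+\log(\omega\eps_0^n/n!)$, so $\osc(\alpha^*)=O(n^2\log n)$. The row sums of $P_t$ are at least $\eta/2$, so $\osc(\alpha_t)=O(n\log n)$. Each error vector from Lemma~\ref{lem:scale} has sum zero. Its inner product with a difference of two of these points is therefore $O(n^{-2})$.

Consider the convex function
\[
\Psi(\alpha):=\sum_a\log s_a(\alpha)-\sum_u\alpha_u=\log\frac{\per(A)}{\per(P^\alpha)} .
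\]
Its gradient is $P^\alpha\one-\one$. Let $D(\alpha',\alpha):=\Psi(\alpha')-\Psi(\alpha)-\langle\nabla\Psi(\alpha),\alpha'-\alpha\rangle\ge0$, and put $D_t:=D(\alpha^*,\alpha_t)$. Expanding the definitions and using the update rule gives
\[
\eta\langle Q\one-\one,\alpha_{t+1}-\alpha^*\rangle=D_t-D_{t+1}-D(\alpha_{t+1},\alpha_t)+O(n^{-2}).
\]
Let $\Delta_{ua}:=\log\bigl((P_{t+1})_{ua}/(P_t)_{ua}\bigr)$. Since $Q$, $P_t$, and $P_{t+1}$ have column sums $1$,
\begin{align*}
\langle Q\one-\one,\alpha_{t+1}-\alpha_t\rangle&=\sum_{u,a}Q_{ua}\Delta_{ua}+\Psi(\alpha_{t+1})-\Psi(\alpha_t),\\
D(\alpha_{t+1},\alpha_t)&=\sum_{u,a}(P_t)_{ua}\bigl(e^{\Delta_{ua}}-1-\Delta_{ua}\bigr).
\end{align*}
For $0\le z\le1/2$ and every real $\Delta$, we have $-z\Delta-(e^\Delta-1-\Delta)\le(1-z)\log(1-z)+z\le z^2$. Apply this with $z=\eta Q_{ua}/(P_t)_{ua}$ and combine the three identities:
\[
\eta\langle Q\one-\one,\alpha_t-\alpha^*\rangle\le D_t-D_{t+1}+\eta\bigl(\Psi(\alpha_t)-\Psi(\alpha_{t+1})\bigr)+\eta^2\sum_{u,a}\frac{Q_{ua}^2}{(P_t)_{ua}}+O(n^{-2}).
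\]
Take expectations and sum over $t$. Convexity of $\Psi$ gives $\Psi(\alpha_0)-\Psi(\alpha_N)\le O(n^{-2})$. Using~\eqref{eq:grad}, the convexity of $f$, and $2\eta/\omega=1/2$, we obtain
\[
\eta\sum_{t<N}\E\bigl[\tfrac12f(\alpha_t)-f(\alpha^*)\bigr]\le\E D_0+O(1).
\]
Finally, $\per(P_0)\le1$ and $\per(P^{\alpha^*})\ge\omega^ne^{-f(\alpha^*)}$. Hence
\[
D_0\le\Psi(\alpha^*)-\Psi(\alpha_0)+O(n^{-2})=O(n\log n).
\]
The average $\bar\alpha$ of $\alpha_0,\dots,\alpha_{N-1}$ therefore satisfies
\[
\E f(\bar\alpha)=O\Bigl(n\sqrt\omega+\frac{n\log n}{\omega N}\Bigr)=O(nN^{-1/3}\log n).
\]
By Markov's inequality, the scaling that defines $P^{\bar\alpha}$ is as required.
\end{proof}

\section{Switching and Congestion Analysis}\label{sec:switch}

Let $\sigma$ and $\rho$ be assignments on lists $W$ and $W'$, where copies of a column are regarded as distinct elements. Draw an arc $a\to b$ whenever $\sigma(a)=\rho(b)$ is a row. The components of this digraph on $W\cup W'$ are directed paths and cycles, including isolated vertices and loops. A column of $W\setminus W'$ can only start a path, and a column of $W'\setminus W$ can only end one. If both assignments are perfect matchings, the paths pair up $W\setminus W'$ with $W'\setminus W$.

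To \emph{switch} a component, exchange the restrictions of $\sigma$ and $\rho$ to it, together with their domains. This produces two assignments with the same product of weights. It reverses the arcs of that component and leaves the others unchanged, so switching again restores the original pair.

Now let $(a_1,\dots,a_m)$ be a path, and let $a=a_j\in W'$. To \emph{cut at $a$}, rename the column $a$ of $\rho$ as a new copy $a'$, and switch the resulting component $(a_1,\dots,a_{j-1},a')$. This gives a pair $(\tau,\chi)$ with $\tau(a')=\rho(a)$ and $B(\tau)B(\chi)=B(\sigma)B(\rho)$. For fixed $a$, cutting is injective, since switching the component of $a'$ undoes it.

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
Take $\sigma$ on $V+a'$ and $\rho$ on $V-a$. Switching the path from $a'$ gives two assignments on copies of $V$. Hence $Z(V+a)Z(V-a)\le Z^2$.

Next take $\sigma$ on $V+a'$ and $\rho$ on $V-a+b'$. At least one of the paths from $a$ and $a'$ does not end at $b'$. Switching it gives assignments on $V$ and $V+b$, up to renaming, and this map is at most two-to-one.

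The last inequality is trivial if $z=a$. Otherwise take perfect matchings $\sigma$ on $V-z+a'$ and $\rho$ on $V-a+b'$. One of the paths from $a$ and $a'$ ends at $b'$. Switching it gives perfect matchings on $V-z+b$ and $V$, and again the map is at most two-to-one.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
\emph{Part (i).} Take independent $\tau_0\sim\pi^{+b}$ on $V+b'$ and $\rho\sim\pi$, and let $(b',a_2,\dots,a_m)$ be the path from $b'$. Switching it turns $\tau_0$ into an assignment $\sigma$ on $V$. The switch is a weight-preserving bijection, so $\sigma\sim\pi$. On this path, $\rho$ has no vacancy and $\tau_0$ has at most one. Hence $k(\tau_0)-k(\sigma)\in\{0,1\}$.

Route from $\tau_0|_V$ to $\sigma$ by assigning $\rho(a_j)$ to $a_j$, for $j=2,\dots,m$ in order. Each of these rows is free when it is needed, and there are at most $n$ moves. The move at $a=a_j$ is exactly the assignment $\tau$ obtained by cutting at $a$, and its companion $\chi$ is an assignment on $V-a+b'$. So the route uses a given move $\tau$ at column $a$ with probability at most
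\[
\frac{B(\tau)Z(V-a+b)}{Z(V+b)\,Z}=\frac{q(\tau)G(a,b)}{c_a\kappa_b}\le\frac{Lq(\tau)}{c_b\kappa_b}.
\]
Cauchy--Schwarz along the route gives the claimed bound.

\emph{Part (ii).} Take independent $\sigma,\rho\sim\pi$. For a path component $P$, let $\sigma^P$ be the result of switching $P$, and put $\Delta_P:=k(\sigma)-k(\sigma^P)$. On $P$, each assignment has at most one vacancy, so $|\Delta_P|\le1$. Cycles contain no vacancies, so $\sum_P\Delta_P=k(\sigma)-k(\rho)$. Switching $P$ preserves probabilities and negates $\Delta_P$. Therefore
\[
\Cov_\pi(k,f)=\E\sum_P\Delta_Pf(\sigma)=\frac12\,\E\sum_P\Delta_P\bigl(f(\sigma)-f(\sigma^P)\bigr).
\]
Route from $\sigma$ to $\sigma^P$ along $P$, as before. Cutting at $a$ now gives a companion on $V-a$. By Lemma~\ref{lem:switch}, the expected number of routes that use a move $\tau$ at $a$ is at most
\[
\frac{B(\tau)Z(V-a)}{Z^2}\le\frac{q(\tau)}{c_a\kappa_a}\le6q(\tau).
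\]
The triangle inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cross}]
Take $\sigma\sim\pi_B$ and an independent perfect matching $\rho$ on $V-z+b'$, drawn with probability proportional to its weight. Regard $b'$ as lying outside $X$. The path from $z$ to $b'$ contains an arc $z'\to a$ that leaves $X$; its row is $u=\sigma(z')=\rho(a)$. With probability at least $1/2$, all edges of $\sigma$ are heavy.

There are at most $n^2$ possible pairs $(u,a)$. So some pair, with $a\notin X$ and with $u$ having a heavy edge into $X$, has the following property: the path enters $a$ through $u$ with probability at least $1/(2n^2)$.

On this event, cutting at $a$ gives a perfect matching $\tau$ on $V-z+a'$ with $\tau(a')=u$, and a perfect matching on $V-a+b'$. The probability of the event is thus at most $h(u,z)B_{ua}\,g(a,b)/g(z,b)$. If $a=b'$, the same bound holds with $b$ in place of $a$.
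\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:recycle}]
Let $\sigma,\rho\sim\pi_B$ be independent, and suppose that distinct columns $z$ and $a$ lie on the same cycle. Rename the column $z$ of $\sigma$ as $z'$, and the column $a$ of $\rho$ as $a'$. The cycle splits into a path from $z'$ to $a'$ and a path from $a$ to $z$. Switching the first gives perfect matchings on $V-z+a$ and $V-a+z$. So this event has probability at most $g(z,a)g(a,z)$.

Let $\mathcal G$ be the event that no cycle contains columns $z,a$ with $g(z,a)g(a,z)\le\gamma$. Then $\Pr[\mathcal G]\ge1-n^2\gamma$.

We pass from the ideal to the recycled execution by at most $M$ merges. Before a merge, two groups of sessions of the same color read independent samples $\sigma$ and $\rho$. After it, they read one common sample. Fix all other randomness and a $\gamma$-separated transcript. Suppose the two groups read the column sets $X$ and $Y$, and let $E_1$ and $E_2$ be the sets of matchings consistent with the values read.

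The transcript has probability $\pi_B(E_1)\pi_B(E_2)$ before the merge and $\pi_B(E_1\cap E_2)$ after it. On $\mathcal G$, no cycle meets both $X$ and $Y$. Switching all cycles that meet $Y$ therefore maps $(E_1\times E_2)\cap\mathcal G$ to pairs whose first member lies in $E_1\cap E_2$. This map is injective and preserves weights, so
\[
\pi_B(E_1\cap E_2)\ge\Pr[(E_1\times E_2)\cap\mathcal G].
\]
Summing over transcripts, each merge decreases the probability of any set of separated transcripts by at most $n^2\gamma$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:batch}]
All permanents in this proof are scaled. Let $V$ be the columns of $A_k$, with exchange ratios $g\le K=32$. The columns $V'$ of $A_{k'}$ are obtained by replacing copies $x_1,\dots,x_j$ of $x$ with new copies $y_1,\dots,y_j$ of $y$, where $j=k-k'$.

Let $z,a\in V'$. Since $V$ contains a copy of $y$, we may assume by symmetry that $z\in V\cap V'$. Take perfect matchings $\sigma$ on $V'-z+a'$ and $\rho$ on $V$. The paths pair $\{a',y_1,\dots,y_j\}$ with $\{z,x_1,\dots,x_j\}$.

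If the path from $a'$ ends at $z$, switching it gives matchings on $V'$ and $V-z+a'$. Such pairs have total weight at most $K\per(V')\per(V)$.

Otherwise, the path from $a'$ ends at some $x_i$, and the path to $z$ starts at some $y_{i'}$. Switching both gives a matching on the columns of $A_{k'+1}$ and a matching on $W=V-x_i-z+a'+y_{i'}$. The first list has permanent $\zeta r_{k'}\per(V')$. To bound $\per(W)$, pair a matching on $W$ with one on $V$ and switch the path from $a'$. This gives
\[
\per(W)/\per(V)\le g(x,a)g(z,y)+g(z,a)g(x,y)\le2K^2 .
\]
There are at most $n^2$ choices of $(i,i')$. Adding the two cases and dividing by $\per(V')\per(V)$, we conclude that
\[
\per(V'-z+a)/\per(V')\le K+2K^2n^2\zeta r_{k'}. \qedhere
\]
\end{proof}

\end{document}
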